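\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\overline{X}}
\newcommand{\XT}{\widetilde{X}}
\newcommand{\GG}{\overline{\Gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lee}{\preccurlyeq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Reg}{Reg}
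\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{bmrk}[thrm]{Remark}

\begin{document}
\title[Homological torsion for Bianchi groups]{Uniform asymptotics of homological torsion for congruence subgroups of Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the torsion in the first homology of a congruence subgroup of a Bianchi group, with coefficients in any invariant lattice in $\Sym^k\C^2\otimes\overline{\Sym^l\C^2}$, $k\neq l$. Its logarithm is given by the $L^2$-torsion up to an error $O(\vol^{2/3+\eps})$, uniformly in the subgroup, the lattice and the imaginary quadratic field. For the full Bianchi group of discriminant $-D$ the error is $O(D^{1/2+\eps})$. We also show that the exponent $2/3$ cannot be lowered.
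\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the growth of torsion in the homology of non-cocompact arithmetic subgroups of $\SL_2(\C)$. We begin with the cocompact case, which serves as a model. Fix integers $k>l\geq0$ and regard
\[
V=\Sym^k\C^2\otimes\overline{\Sym^l\C^2}
\]
as a real representation of $\SL_2(\C)$. These are exactly the irreducible real representations which are strongly acyclic in the sense of Bergeron and Venkatesh \cite{BV}. Suppose that a cocompact arithmetic group preserves a lattice $L\subset V$, and let $\Gamma_i$ be congruence subgroups whose injectivity radii tend to infinity. It is proved in \cite{BV} that
\begin{equation}\label{eqBV}
\lim_{i\to\infty}\frac{\log|H_1(\Gamma_i;L)_{tors}|}{\vol(\Gamma_i\backslash\HH)}=c_{k,l}:=\frac{(l+1)\bigl(3(k+1)^2-(l+1)^2\bigr)}{6\pi}.
\end{equation}
Up to sign, $c_{k,l}$ is the $L^2$-torsion per unit volume. It is twice the constant attached to $V$ as a complex representation, because $V\otimes_\R\C=V\oplus\overline V$. In \cite{ABB} the result was extended to Benjamini--Schramm convergent sequences of closed manifolds with injectivity radius bounded below.

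Now let $F$ be the imaginary quadratic field of discriminant $-D$, let $\OO$ be its ring of integers and let $\Gamma_D=\SL_2(\OO)$ be the Bianchi group. A congruence subgroup of $\Gamma_D$ is a subgroup which contains the kernel $\Gamma(N)$ of reduction modulo some integer $N\geq1$. These groups have cusps, and the cusps create rational homology. The regulator of this homology competes with the torsion.

For fixed $D$, several inequalities in the direction of \eqref{eqBV} are known. Let $L(m)=\Sym^{2m}\OO^2$ and $\overline L(m)=L(m)\oplus L(m)^*$. For $m\geq3$, the main theorem of Pfaff \cite[Theorem 1.1]{Pf} gives
\begin{equation}\label{eqPf}
\liminf_{i\to\infty}\frac{\log|H_1(\Gamma_i;\overline L(m))_{tors}|}{\vol(\Gamma_i\backslash\HH)}\geq\frac{2m(m+1)-12}{\pi}
\end{equation}
for congruence subgroups $\Gamma_i$ of a fixed torsion-free group, under a hypothesis on their numbers of cusps. For cusp-uniform sequences of torsion-free congruence subgroups, Raimbault \cite[Theorem A]{Ra1} showed that the upper limit in \eqref{eqBV} is at most $c_{k,l}$. For self-dual $L$, and under related hypotheses on the sequence, M\"uller and Rochon \cite[Theorem 1.1]{MR} showed that the lower limit is at least $c_{k,l}/2$, and they conjectured \eqref{eqBV}. The problem of letting $D$ vary was raised in \cite[\S1.3.5]{Ra2}.

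Our main result is an asymptotic formula with a power-saving error term, valid for all congruence subgroups of all Bianchi groups simultaneously.

\begin{thrm}\label{Main}
Let $k>l\geq0$ and $\eps>0$. Let $\Gamma$ be a congruence subgroup of index $n$ in a Bianchi group $\Gamma_D$, with $-1\notin\Gamma$ if $k+l$ is odd. Let $X=\Gamma\backslash\HH$ and let $L$ be any $\Gamma$-invariant lattice in $V$. Then
\[
\log|H_1(\Gamma;L)_{tors}|=c_{k,l}\vol(X)+O\bigl(\vol(X)^{2/3+\eps}\bigr).
\]
If $k-l\geq2$, the error term can be replaced by $O(n^{2/3+\eps}D^{1/2+\eps})$. The implied constants depend only on $k$, $l$ and $\eps$.
\end{thrm}

The group $\Gamma$ may have torsion, and nothing is assumed about its cusps. The condition on $-1$ is necessary, since otherwise the homology is killed by $2$. To compare the two error terms, recall Humbert's formula $\vol(\Gamma_D\backslash\HH)=D^{3/2}\zeta_F(2)/4\pi^2$, which gives $\vol(X)\asymp nD^{3/2}$. We single out two special cases. The first replaces \eqref{eqPf}, and the second settles the discriminant aspect.

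\begin{kor}\label{Cor}
\textup{(a)} Let $m\geq1$, and let $\Gamma_i\subset\Gamma_{D_i}$ be congruence subgroups whose covolumes tend to infinity. Then
\[
\lim_{i\to\infty}\frac{\log|H_1(\Gamma_i;\overline L(m))_{tors}|}{\vol(\Gamma_i\backslash\HH)}=\frac{4m(m+1)}{\pi}+\frac{2}{3\pi}.
\]
\textup{(b)} If $k+l$ is even and $L\subset V$ is a $\Gamma_D$-invariant lattice, then
\[
\log|H_1(\Gamma_D;L)_{tors}|=\frac{c_{k,l}\,\zeta_F(2)}{4\pi^2}\,D^{3/2}+O(D^{1/2+\eps}).
\]
\end{kor}

The exponent $2/3$ is optimal. In the following case, which includes all the lattices in \eqref{eqPf}, we find the sign and the exact order of the error.

\begin{thrm}\label{Sharp}
Let $l=0$ and $k\geq3$. Fix $D$ and a $\Gamma_D$-invariant lattice $L\subset V$. There are constants $C_1,C_2>0$ such that for all large primes $p$ inert in $F$, with $v_p=\vol(\Gamma(p)\backslash\HH)$,
\[
C_1v_p^{2/3}\log v_p\leq c_{k,0}\,v_p-\log|H_1(\Gamma(p);L)_{tors}|\leq C_2v_p^{2/3}\log v_p.
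\]
\end{thrm}

The proof has three parts. First we estimate the Reidemeister torsion of $X$. There is no fixed orbifold covered by all the $X$, so we remove the thin part, double what remains, and apply M\"uller's theorem \cite{Mu} to the resulting closed manifold. We have no lower bound for the small eigenvalues of the double. They occur on both sides of M\"uller's identity, however, and can be cancelled.

The error in this step is a sum over short elements of $\Gamma$. The second part bounds it by studying the distribution of traces in arbitrary open subgroups of $\SL_2(\widehat\OO)$. Estimates for characters of compact $p$-adic groups were used for a similar purpose by Fr\k{a}czyk \cite{Fr}.

The third part bounds the regulators. Raimbault \cite{Ra1} identified the integrality of Eisenstein classes as the obstacle here, and Pfaff and Raimbault \cite{PR} estimated denominators of their constant terms. We express all periods of these classes by Eisenstein--Kronecker numbers. This idea goes back to Sczech \cite{Sc} and Ito \cite{It}, and it has been developed much further in \cite{BCG}. We need bounds for the denominators and for all Galois conjugates which are uniform in the level and the field, so we give the calculation in full.

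Section \ref{secheat} treats the Reidemeister torsion, and section \ref{sechom} relates it to integral homology. Section \ref{seccong} contains the estimates for congruence subgroups and section \ref{seceis} those for Eisenstein classes. The results stated above are proved in section \ref{secproof}.

Error terms for the analytic torsion of principal congruence subgroups of a fixed group have recently been obtained by Berland \cite{Be}, in a much more general setting. His applications to cohomology assume that the rational cohomology vanishes, which is not the case for the groups $\Gamma(N)$, $N\geq3$, considered here.

\section{Heat kernels and the asymptotics of Reidemeister torsion}\label{secheat}

Let $\Gamma$, $X$ and $L$ be as in Theorem \ref{Main}. Then $V$ is a module over the image $\GG$ of $\Gamma$ in $\PSL_2(\C)$. Unless we say otherwise, implied constants and constants called $C$ depend only on $k$, $l$, $\eps$ and the parameter $b$ introduced below.

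A point $(z,y)\in\HH=\C\times\R_{>0}$ defines the Hermitian norm
\begin{equation}\label{norm}
\|(\alpha,\beta)\|^2=y^{-1}|\alpha-z\beta|^2+y|\beta|^2
\end{equation}
on $\C^2$. This induces an equivariant metric on the real flat bundle with fibre $V$. The covolume of $L$ is the same at every point, and we rescale the metric on $V$ so that it is one. On $\HH$ and on $X$ the Laplacians on $V$-valued $q$-forms satisfy
\begin{equation}\label{gap}
\Delta_q\geq\nu^2,\qquad \nu:=(k-l)/2.
\end{equation}
To see this, put $\nu'=(k+l+2)/2$. By Kuga's lemma, a unitary principal series with lowest $\mathrm{SU}(2)$-type of dimension $2m+1$ contributes a value $\nu^2+\nu'^2-m^2+\lambda^2$ with $\lambda\in\R$, and it contributes only if $m\leq\nu'$. The remaining irreducible unitary representations contribute at least $\nu^2+\nu'^2-1$.

Let $\theta_q(t)$ be the pointwise trace of $e^{-t\Delta_q}$ on $\HH$. By \cite[5.9.3, Example 3]{BV},
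\begin{equation}\label{L2}
\frac12\sum_q(-1)^{q+1}q\,\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty\theta_q(t)t^{s-1}dt=c_{k,l}.
\end{equation}

An imaginary quadratic integer outside $[-2,2]$ has distance at least $\sqrt3/2$ from this interval. Hence the translation lengths of loxodromic elements of $\Gamma$ have an absolute positive lower bound. Fix $\eps_0\in(0,1)$ smaller than half this bound and smaller than the Margulis constant, and put $y_0=100/\eps_0$.

For $\xi\in\mathbb P^1(F)$ let $\Lambda_\xi$ be the group of unipotent elements of $\Gamma$ fixing $\xi$. Let $y_\xi$ be the height in coordinates in which $\xi=\infty$ and the shortest translation in $\Lambda_\xi$ has length one. By Shimizu's lemma the horoballs $y_\xi>1$ are disjoint. Put
\[
\XT=\{x\in\HH: y_\xi(x)\leq y_0\text{ for all }\xi\},\qquad\XX=\Gamma\backslash\XT .
\]
Let $\kappa$ be the number of cusps of $\Gamma$, and let $T_1,\dots,T_\kappa$ be the corresponding flat tori $\Lambda_\xi\backslash\{y_\xi=y_0\}$. Let $\Theta\geq2$ be an upper bound for their diameters. The subgroup $\Gamma\cap\Gamma(3)$ has bounded index, and its non-trivial elements are unipotent or loxodromic. They move all points of $\XT$ by a distance $\gg1$, so that
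\begin{equation}\label{proper}
\#\{\gamma\in\Gamma: d(x,\gamma x)\leq10\}\ll1\qquad(x\in\XT).
\end{equation}

For $0<b<\nu$ and $R\geq10$ define
\begin{equation}\label{defE}
\EE=e^{-bR}\vol(X)+\int_{\XX}\ \sum_{\substack{1\neq\gamma\in\GG\\ d(x,\gamma x)\leq R}}e^{-(1+b)d(x,\gamma x)}\,dx.
\end{equation}
Call a point \emph{thin} if some $1\neq\gamma\in\GG$ moves it by at most $10$. The thin points of $\XX$ have volume $O(\EE)$. In particular $1\leq\kappa\ll\EE$.

By \emph{bounded geometry} we mean a lower bound for the injectivity radius, together with bounds for the metrics and all their derivatives in normal coordinates and in flat frames orthonormal at the centre. All bounds are independent of $D$, $\Gamma$ and $L$.

\begin{lem}\label{double}
There is a compact $3$-manifold $M\subset\XX$, disjoint from the singular locus, such that all points within distance $4$ of $X\setminus M$ are thin, and with the following property. The double $Y$ of $M$, with the doubled local system $L$, carries metrics of bounded geometry for which $L$ has covolume one. They agree with the given metrics at distance more than $1/2$ from $X\setminus M$.
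\end{lem}

\begin{proof}
We use a function of the kind considered in \cite{BGS}. Let $\varphi$ be smooth, equal to $1$ on $[0,\eps_0/2]$ and to $0$ on $[\eps_0,\infty)$, with $\varphi'<0$ in between. Put
\[
f(x)=\sum_{1\neq\gamma\in\GG}\varphi(d(x,\gamma x)),\qquad M=\{f\leq1/2\}.
\]
The set $\{f<1\}$ lies in $\XX$, and there the injectivity radius is at least $\eps_0/4$.

Let $1/4\leq f(x)\leq3/4$. The elements contributing to $f(x)$ generate an elementary group, and neither they nor their pairwise products are loxodromic. They therefore have a common fixed point in $\HH\cup\partial\HH$. Along the ray from this point through $x$, each function $\log\sinh(d(\cdot,\gamma\,\cdot)/2)$ has derivative at least $1$. By \eqref{proper}, one term of $f(x)$ lies in a fixed compact subset of $(0,1)$. Thus $|\nabla f(x)|\gg1$, and all derivatives of $f$ are bounded. The gradient flow gives a collar of $\partial M$ of fixed width, with uniformly controlled coordinates. On a smaller collar we interpolate to a product metric, and we pull back the metric of the bundle by a smooth map which collapses a neighbourhood of $\partial M$ onto $\partial M$. This preserves the covolume of $L$. The resulting metrics can be doubled.
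\end{proof}

We next choose compatible finite models for $\XX$ and $Y$. Fix a small absolute $\delta>0$. Take a maximal $\delta$-separated set among the points at distance at least $1$ from $X\setminus M$. Extend it to a maximal $\delta$-separated set in $\XX$, and extend its two copies to one in $Y$. Cover $Y$, and cover $\XT$ equivariantly, by balls with these centres and with radii in $[2\delta,3\delta]$. Corresponding balls are given the same radius. All intersections of these sets are Euclidean convex, in normal coordinates on $Y$ and in upper half-space coordinates adapted to the nearest horoball on $\XT$.

We may assume that each non-empty intersection contains a ball of radius $\gg1$. Indeed, start with all radii equal to $2\delta$. Whenever a non-empty intersection contains no ball of radius $\delta'/3$, increase by $\delta'$ the radii of the balls involved and of all balls corresponding to them. Each intersection is treated at most once, so each radius is increased $O(1)$ times. For a small absolute $\delta'$ the radii stay below $3\delta$.

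Let $\CC(Y)$ be the complex of alternating \v{C}ech cochains on $Y$ with values in $V$, and let $\CC(X)$ be the complex of $\GG$-equivariant ones on $\XT$. Both contain the lattice of $L$-valued cochains. We define inner products by choosing one simplex of the nerve in each orbit and using the metric of $V$ at a point of the corresponding intersection. The same choices are made on the common part. The lengths of these complexes and the norms of their differentials are $O(1)$.

For a finite complex $\CC$ of Euclidean spaces, the logarithmic Reidemeister torsion is
\[
\tau(\CC)=\sum_q(-1)^{q+1}\sum_\sigma\log\sigma,
\]
where $\sigma$ runs over the non-zero singular values of $d:\CC^q\to\CC^{q+1}$. Let $\CC_\Z$ be a subcomplex of lattices, and let $\Reg_q$ be the covolume of $H^q(\CC_\Z)_{free}$ for the quotient norm. Then, as in \cite[\S2.2]{BV},
\begin{equation}\label{Rtors}
\tau(\CC)=\sum_q(-1)^q\bigl(\log|H^q(\CC_\Z)_{tors}|-\log\Reg_q+\log\covol\CC^q_\Z\bigr).
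\end{equation}
Since $Y$ is closed and odd-dimensional and $L$ has covolume one, M\"uller's theorem \cite{Mu} gives the analogous identity
\begin{equation}\label{CM}
\tau_{an}(Y):=\frac12\sum_q(-1)^qq\log{\det}'\Delta_q^Y=\sum_q(-1)^q\bigl(\log|H^q(Y;L)_{tors}|-\log\Reg_q^{an}\bigr).
\end{equation}
Here ${\det}'$ is the zeta-regularized determinant, and $\Reg_q^{an}$ is formed with the $L^2$-norm of harmonic forms. The following comparison is of a standard type, cf.\ \cite{GS}.

\begin{lem}\label{compare}
Consider $\CC(Y)$ and the $L^2$-de Rham complex of $Y$, or $\CC(X)$ and the maximal $L^2$-de Rham complex of $\XX$. The de Rham isomorphism and its inverse have norm $O(1)$. If $\sigma_1\leq\sigma_2\leq\dots$ and $\sigma_1'\leq\sigma_2'\leq\dots$ are the non-zero singular values of the two differentials in a given degree, then $\min(1,\sigma_j)\asymp\min(1,\sigma_j')$. Missing values are read as $\infty$.
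\end{lem}

\begin{proof}
Form the \v{C}ech--de Rham double complex. A partition of unity with bounded gradients contracts its augmented rows. The Poincar\'e operators of \cite[\S4]{IL}, averaged over the finite stabilizers, contract its augmented columns. These operators are uniformly bounded in $L^2$ on convex sets of bounded diameter and of inradius $\gg1$. So the two complexes are homotopy equivalent by maps $\alpha,\beta$ and homotopies which are $O(1)$ in the graph norms. This proves the first assertion.

Let $x$ lie in the span of the first $j$ singular vectors of one complex. Then $\|d\alpha x\|\ll\sigma_j\|x\|$. Reading the identity $x=\beta\alpha x+dhx+hdx$ modulo $\ker d$ gives
\[
\|x\|\ll\operatorname{dist}(\alpha x,\ker d)+\sigma_j\|x\|.
\]
If $\sigma_j$ is below a small constant, the min-max principle yields $\sigma_j'\ll\sigma_j$. The situation is symmetric, and the second assertion follows.
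\end{proof}

\begin{lem}\label{cusp}
The non-zero singular values of $\CC(X)$ are $\gg\Theta^{-C}$. For a class $\eta\in H^q(\CC(X))=H^q(\Gamma;V)$ one has $\|\eta\|^2\asymp\sum_j\|\eta|_{T_j}\|^2$, where the norms on the right are those of harmonic forms. In particular, restriction to the boundary is injective.
\end{lem}

\begin{proof}
Trivialize the bundle on $T_j$ by the action of the unipotent group. The metric becomes constant, and on the Fourier mode $\lambda$ the differential is $2\pi i\lambda\wedge{}$ plus a bounded term which is strictly triangular on $V$. For $\lambda\neq0$ let $\iota$ be contraction with $\lambda/|\lambda|$. Then $d\iota+\iota d$ is $2\pi i|\lambda|$ plus a bounded nilpotent operator. Since $|\lambda|\gg\Theta^{-1}$, its inverse is $O(\Theta^C)$. The mode $\lambda=0$ is a fixed finite-dimensional complex. Hence the harmonic forms are invariant, and an exact form $\beta$ on $T_j$ has a primitive of norm $O(\Theta^C\|\beta\|)$.

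Now let $\beta$ be a closed form on $\XX$. On the collars $y_0/2\leq y_\xi\leq y_0$, integrate in the vertical direction, average over the initial height, and use the preceding paragraph. This gives $\beta=\beta_0+d\alpha_0$, where $\beta_0$ is the pull-back of the harmonic representatives on the tori, $\|\beta_0\|\ll\|\beta\|$ and $\|\alpha_0\|\ll\Theta^C\|\beta\|$. By averaging, both forms are invariant under the full stabilizers of the cusps.

Let $\psi$ be a cut-off function on the collars, equal to $1$ near the boundary. The form $\beta'=\beta-d(\psi\alpha_0)-\psi\beta_0$ extends by zero to $X$, and $d\beta'=-d\psi\wedge\beta_0$. On $X$ we have $\beta'=dd^*\Delta^{-1}\beta'+d^*\Delta^{-1}d\beta'$. By \eqref{gap} we obtain a form $\alpha$ on $\XX$ with
\[
\|\alpha\|\ll\Theta^C\|\beta\|,\qquad\|\beta-d\alpha\|\ll\|\beta_0\|.
\]
If $\beta$ is exact, then $\beta_0=0$. Both assertions now follow from Lemma \ref{compare}.
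\end{proof}

\begin{prop}\label{PropRT}
One has
\[
\tau(\CC(X))=c_{k,l}\vol(X)+O\bigl(\EE\log\Theta+\EE\log\log(3+\vol(X))\bigr).
\]
\end{prop}

\begin{proof}
Put $\Xi_q(t)=\Tr e^{-t\Delta_q^Y}-2\vol(X)\theta_q(t)$.

\emph{Step 1: $\Xi_q(t)\ll\EE$ for all $t\geq1$.} On $X$ and on $\HH$ write
\[
e^{-t\Delta}=\int_\R g_t(u)\cos\bigl(u\sqrt{\Delta-\nu^2}\bigr)du,\qquad g_t(u)=(4\pi t)^{-1/2}e^{-t\nu^2-u^2/4t}.
\]
Each derivative of $g_t$ is $O(e^{-b|u|})$, uniformly in $t\geq1$. Thus, if $g_t$ is multiplied by a cut-off function with bounded derivatives which vanishes for $|u|\leq r$, the resulting operator $G$ satisfies $\|\Delta^mG\|\ll_me^{-br}$.

Split $g_t$ smoothly into a part supported in $|u|\geq R-1$ and a part supported in $|u|\leq R$. By \eqref{proper} and the Sobolev inequality, the first part has kernel $O(e^{-bR})$ over $\XX$ and on $\HH$. Let $K(x,x')$ be the kernel of the second part on $\HH$. By finite propagation speed \cite{CGT} it vanishes for $d(x,x')>R$. For the same reason, the Sobolev norms of $K(x,\cdot)$ outside the ball of radius $r$ are $O(e^{-br})$. Now $|K(x,x')|$ depends only on $d(x,x')$, and there are $\gg e^{2r}$ disjoint unit balls centred on the sphere of radius $r+1$. Hence $|K(x,x')|\ll e^{-(1+b)d(x,x')}$. Summing over $\GG$ gives
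\begin{equation}\label{heatX}
\int_{\XX}\bigl|\tr e^{-t\Delta_q^X}(x,x)-\theta_q(t)\bigr|dx\ll\EE.
\end{equation}

Let $\chi:X\to[0,1]$ have bounded derivatives, vanish within distance $1$ of $X\setminus M$, and equal $1$ beyond distance $2$. Multiplication by $\chi$ defines an operator $J$ from pairs of forms on $X$ to forms on $Y$, and
\[
e^{-t\Delta^Y}J-Je^{-t\Delta^X}=-\int_0^te^{-(t-s)\Delta^Y}[\Delta,\chi]e^{-s\Delta^X}ds.
\]
The commutator is a sum of $O(\EE)$ first order operators $B$ with bounded coefficients, each supported in a small ball. By local elliptic regularity, for $s\geq1/2$ the trace norms of $Be^{-s\Delta^X}$ and $e^{-s\Delta^Y}B$ are $O(e^{-\nu^2s})$ and $O(1)$ respectively. We use the first bound for $s\geq1/2$, and the second one, at time $t-s$, for $s\leq1/2$. The integral therefore has trace norm $O(\EE)$. Multiply by $J^*$ and take traces. The heat kernel of $Y$ is bounded for $t\geq1$, and $\{\chi\neq1\}$ has volume $O(\EE)$. Together with \eqref{heatX} this proves the claim.

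\emph{Step 2: small times.} We claim that
\begin{equation}\label{small}
\Xi_q(t)=a_0t^{-3/2}+a_1t^{-1/2}+O(\EE t^{1/2})\quad(0<t\leq1),\qquad a_0,a_1\ll\EE.
\end{equation}
For the contribution of the thin points this follows from the local heat expansion, which is uniform under bounded geometry. If $x$ is not thin and $r=\min_{\gamma\neq1}d(x,\gamma x)$, the ball of radius $r/2-2$ around $x$ in $Y$ is a hyperbolic ball. By finite propagation speed, the pointwise heat trace at $x$ differs from $\theta_q(t)$ by $O(e^{-r^2/Ct})=O(te^{-(1+b)r})$. The integral of this is $O(t\EE)$.

\emph{Step 3: truncated determinants.} Let $t_0=C\log(3+\vol(X))$ with $C$ large, and put $\sigma_0=t_0^{-1/2}$. We split each torsion, analytic or combinatorial, as $\tau=\tau^>+\tau^\leq$, where $\tau^\leq$ is the finite sum of the terms $(-1)^{q+1}\log\sigma$ with $0<\sigma\leq\sigma_0$.

Since $\theta_q(t)\ll e^{-\nu^2t}$ for $t\geq1$, Step 1 gives $\Tr e^{-t_0\Delta^Y}\ll\EE$. Hence, for every fixed $A$, the operator $\Delta^Y$ has $O_A(\EE)$ eigenvalues in $[0,A\sigma_0^2]$. Remove the eigenvalues in $[0,\sigma_0^2]$ from the heat trace, and compare the derivative at $0$ of its normalized Mellin transform with that of $2\vol(X)\theta_q$. The range $t\leq1$ contributes $O(\EE)$ by \eqref{small}. The range $1\leq t\leq t_0$ contributes $O(\EE\log t_0)$ by Step 1. For $t\geq t_0$ both traces are $O(\EE e^{-t/t_0})$. By \eqref{L2},
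\[
\tau_{an}^>(Y)=2c_{k,l}\vol(X)+O(\EE\log t_0).
\]

\emph{Step 4: return to $X$.} The Betti numbers of $(Y,V)$ are $O(\EE)$. So \eqref{Rtors}, \eqref{CM} and Lemma \ref{compare} give $\tau(\CC(Y))=\tau_{an}(Y)+O(\EE)$. By the same lemma, $\CC(Y)$ has $O(\EE)$ singular values in $(0,\sigma_0]$, and $\tau^\leq(\CC(Y))=\tau_{an}^\leq(Y)+O(\EE\log t_0)$. Hence
\[
\tau^>(\CC(Y))=2c_{k,l}\vol(X)+O(\EE\log t_0).
\]
The differentials of $\CC(Y)$ and $\CC(X)\oplus\CC(X)$ agree after deleting $O(\EE)$ rows and columns. For every $\sigma\geq0$, their numbers of singular values exceeding $\sigma$ therefore differ by $O(\EE)$. As all singular values are $O(1)$, partial summation gives $2\tau^>(\CC(X))=\tau^>(\CC(Y))+O(\EE\log t_0)$. It also follows that $\CC(X)$ has $O(\EE)$ singular values in $(0,\sigma_0]$. Thus $\tau^\leq(\CC(X))\ll\EE\log\Theta$ by Lemma \ref{cusp}.
\end{proof}

\section{Torsion in the homology and regulators}\label{sechom}

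Fix an integer $N$ divisible by $3$ with $\Gamma(N)\subset\Gamma$, and put $P=ND$. A quantity is \emph{polynomially bounded} if it is at most $P^C$. The group $\Gamma(N)$ is torsion-free and its cusp stabilizers are unipotent. We realize $V$ as the space of polynomials of bidegree $(k,l)$ in $e_1,e_2$ and $\bar e_1,\bar e_2$, and we let $L_0$ be the $\OO$-span of the monomials. Put $u(\lambda)=\left(\begin{smallmatrix}1&\lambda\\0&1\end{smallmatrix}\right)$.

Let $h$ be the class number of $F$. Choose $\vartheta_1,\dots,\vartheta_h$ in the standard fundamental domain of $\SL_2(\Z)$ such that the fractional ideals $\cc_i=\Z+\Z\vartheta_i$ represent the ideal classes. Then $\cc_i^{-1}$ is integral of norm $m_i\leq\sqrt D$, and $\operatorname{Im}\vartheta_i=\sqrt D/2m_i$.

\begin{lem}\label{lattice}
There is a polynomially bounded positive integer $m$ which annihilates $H_0(\Gamma(N);L)$ and such that, after multiplying $L$ by a complex scalar, $mL_0\subset L\subset L_0$.
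\end{lem}

\begin{proof}
Let $\mathcal I\subset\End_\OO(L_0)$ be the image of the augmentation ideal of $\Z[\Gamma(N)]$. Let $\mathsf e,\mathsf e'$ and $\mathsf f,\mathsf f'$ be the raising and lowering operators on the two factors of $V$. For $\lambda\in N\OO$ we have
\[
(k+l)!\,(\lambda\mathsf e+\bar\lambda\mathsf e')=(k+l)!\,\log u(\lambda)\in\mathcal I.
\]
So $\mathcal I$ contains $(k+l)!N$ times $\mathsf e+\mathsf e'$ and $\sqrt{-D}(\mathsf e-\mathsf e')$, and likewise for $\mathsf f$.

Call a word in $\mathsf e\pm\mathsf e'$, $\mathsf f\pm\mathsf f'$ even or odd according to its number of minus signs. Interchanging the two factors of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ changes the sign of the odd words. As $k\neq l$, it turns $V$ into an inequivalent irreducible representation. By Burnside's theorem for the sum of the two representations, the non-empty even words span all rational matrices in the monomial basis, and so do the odd words. These linear relations do not involve $N$ or $D$. Hence $\mathcal I\supset m\End_\OO(L_0)$ with $m$ polynomially bounded. In particular $m\in\mathcal I$, which is the first assertion.

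The lattice $L'=\End_\OO(L_0)L$ satisfies $mL'\subset L\subset L'$. It has the form $\mathfrak aL_0$ for an $\OO$-lattice $\mathfrak a\subset\C$, and after scaling $\mathfrak a=\cc_i^{-1}$ for some $i$. Replace $m$ by $mm_i$.
\end{proof}

We scale $L$ in this way. The factor by which the metric of $V$ was normalized then lies between $P^{-C}$ and $P^C$. For $0\neq v\in\OO^2$, the unipotent map $w\mapsto w+N\det(v,w)v$ lies in $\Gamma$ and has displacement at most $N\|v\|^2$. Therefore
\begin{equation}\label{height}
\|v\|^2\gg N^{-1}\quad\text{at every point of }\XT.
\end{equation}

A \emph{frame} is a matrix $g=\gamma\left(\begin{smallmatrix}\vartheta_i&-1\\1&0\end{smallmatrix}\right)$ with $\gamma\in\Gamma_D$. Every cusp is $g\infty$ for some frame $g$, see \cite[Chapter 7.2]{EGM}. In the coordinates given by $g$, the group $\Lambda_\xi$ becomes a lattice $\Lambda$ with $N\cc_i^{-2}\subset\Lambda\subset\cc_i^{-2}\subset\OO$, and $L$ becomes a lattice commensurable with $L_0$ with polynomially bounded indices. In particular, $\kappa$, the diameters of the tori and their heights are polynomially bounded, and we may take $\Theta\leq P^C$.

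By the proof of Lemma \ref{cusp} and the K\"unneth formula, the harmonic forms of degrees $1$ and $2$ on $\C/\Lambda$ have the orthogonal complex basis
\begin{gather*}
\omega^+=dz\,(ze_1+e_2)^k\bar e_1^{\,l},\qquad\omega^-=d\bar z\,e_1^k(\bar z\bar e_1+\bar e_2)^l,\\
\omega^{\circ}=dz\wedge d\bar z\,(ze_1+e_2)^k(\bar z\bar e_1+\bar e_2)^l.
\end{gather*}
For $\eta\in H^q(\Gamma(N);V)$, $q=1,2$, we call the coefficients of these forms in the restrictions of $\eta$ to the cusps, in all frames, the \emph{coordinates} of $\eta$. Let $|\eta|$ be the maximum of their absolute values. Two frames at the same cusp give the same coordinates up to roots of unity, and $|\eta|$ is $\Gamma_D$-invariant. Lemma \ref{cusp} gives
\begin{equation}\label{coord}
P^{-C}|\eta|\leq\|\eta\|\leq P^C|\eta|\qquad(\eta\in H^q(\Gamma;V)).
\end{equation}

The integral classes on a torus are easily located. Put $\varrho=\int_{\C/\Lambda}dz\wedge d\bar z=\pm[\OO:\Lambda]\sqrt{-D}$. Taking the coefficient of $e_2^k\bar e_2^{\,l}$ in the coinvariants shows that
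\begin{equation}\label{int2}
H^2(\Lambda;L_0)_{free}=\varrho^{-1}\OO\omega^\circ .
\end{equation}
For a positive integer $C$ we also have
\begin{equation}\label{int1}
C(\OO\omega^++\OO\omega^-)\subset H^1(\Lambda;L_0)_{free}\subset(C\varrho)^{-1}(\OO\omega^++\OO\omega^-).
\end{equation}
The first inclusion follows by integrating $\omega^\pm$ from $0$ to $\lambda\in\Lambda$. The second follows from the first by taking cup products with respect to the invariant bilinear form on $V$. Indeed, $\omega^+$ and $\omega^-$ are isotropic, and their product is a fixed non-zero rational multiple of $\varrho$.

From now on $\Reg_q$ denotes the covolume of $H^q(\GG;L)_{free}$ in $H^q(\CC(X))$.

\begin{prop}\label{PropHom}
One has
\[
\log|H^2(\GG;L)_{tors}|=\tau(\CC(X))-\log\Reg_1+\log\Reg_2+O(\EE\log P).
\]
If $\Gamma$ is torsion-free, the error is $O(\log P)$.
\end{prop}

\begin{proof}
We apply \eqref{Rtors}. The representation $V$ is self-dual, so Lemma \ref{lattice} also applies to $L^*$. Thus $H^0(\GG;L)=0$, and $H^1(\GG;L)_{tors}\cong H_0(\GG;L^*)$ has polynomially bounded order. The nerve of our cover of $\XT$ is contractible. If $\Gamma$ is torsion-free, it acts freely on the nerve and has cohomological dimension $2$, and the proof is complete.

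In general, $O(\EE)$ orbits of simplices have non-trivial stabilizers, and these have bounded order. The equivariant cohomology spectral sequence \cite[VII.7]{Br} shows that $H^q(\CC(X)_\Z)\to H^q(\GG;L)$ has kernel and cokernel of order $e^{O(\EE)}$ in the relevant bounded range of degrees. For $q>2$, the group $H^q(\GG;L)$ is a Farrell cohomology group. In its spectral sequence \cite[X.4]{Br} the free orbits do not contribute, so it has order $e^{O(\EE)}$.

It remains to bound $\covol\CC^q(X)_\Z$. By \eqref{height} and Minkowski's second theorem, all successive minima of $\OO^2$ at a point of $\XT$ are polynomially bounded. Taking monomials, we see that the same holds for $L$. Since $L$ has covolume one, its first minimum is at least $P^{-C}$. A simplex contributes the sublattice of $L$ on which its stabilizer acts by the orientation character. Signed sums over the stabilizer show that the successive minima of this sublattice also lie between $P^{-C}$ and $P^C$. So each of the $O(\EE)$ non-free orbits contributes $O(\log P)$, and the free orbits contribute zero.
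\end{proof}

\begin{lem}\label{easyreg}
One has $\Reg_1\geq P^{-C\kappa}$ and $P^{-C\kappa}\leq\Reg_2\leq P^{C\kappa}$.
\end{lem}

\begin{proof}
The lattices have rank $O(\kappa)$. By \eqref{coord}, \eqref{int2} and \eqref{int1}, their non-zero elements have norm at least $P^{-C}$. Minkowski's theorem gives the lower bounds.

For the manifold $\Gamma(N)\backslash\XT$, Poincar\'e duality gives the exact sequence
\begin{equation}\label{exact}
H^2(\Gamma(N);L)\to H^2(\Gamma(N)\backslash\partial\XT;L)\to H_0(\Gamma(N);L).
\end{equation}
By Lemma \ref{lattice} and \eqref{int2}, the real vector space $H^2(\Gamma(N);V)$ is spanned by integral classes with polynomially bounded coordinates. Their transfers span $H^2(\GG;V)$ and have the same property. Hadamard's inequality gives the upper bound.
\end{proof}

\section{Conjugacy classes in congruence subgroups}\label{seccong}

In this section we estimate $\EE$. We first need a form of the well-known comparison between level and index which is uniform in $F$, cf.\ \cite[\S2.1]{Ra1}.

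\begin{lem}\label{level}
The integer $N$ can be chosen with $N\ll n^4$.
\end{lem}

\begin{proof}
Let $G_p=\SL_2(\OO\otimes\Z_p)$, and let $H$ be the closure of $\Gamma$ in $\prod_pG_p$. It has index $n$. Let $\Sigma$ be the set of primes with $G_p\not\subset H$.

Suppose that $p\in\Sigma$, $p\geq7$, and that $H$ projects onto $G_p$. By Goursat's lemma, $G_p/(H\cap G_p)$ is a quotient of a closed subgroup of $\prod_{p'\neq p}G_{p'}$. Since $G_p$ is perfect, this group maps onto $\PSL_2(\mathbb F_p)$ or $\PSL_2(\mathbb F_{p^2})$. By Dickson's classification these groups are not involved in any $G_{p'}$, a contradiction. So the projection is proper. Its index is at least $p$, because $G_p$ is generated by pro-$p$ subgroups. Hence $\prod_{p\in\Sigma}p\leq30n$.

The kernel of reduction modulo $p$ in $G_p$ is a normal pro-$p$ group. Its orbits on the cosets of $H$ have a common size $p^{f_p}$, which divides $n$. So the $p^{f_p+1}$-th power of any unipotent element of $G_p$ lies in $H$. The upper and lower unipotent matrices of level $p^e$ generate a group containing the principal congruence subgroup of level $p^{2e}$, by the Gauss decomposition. We may therefore take $N=3\prod_{p\in\Sigma}p^{2f_p+2}$.
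\end{proof}

Fix such an $N$. We write $A\lee B$ if $A\ll(nD)^\eps B$ for every $\eps>0$. Let $S$ be the set of primes of $F$ dividing $N$. Then $C^{|S|}\lee1$ for each constant $C$. By Rankin's trick, the number of ideals of polynomially bounded norm which are supported on $S$ is $\lee1$.

Let $G_v=\SL_2(\OO_v)$. From now on $H$ is the closure of $\Gamma$ in $G_S=\prod_{v\in S}G_v$. Give $\OO_v$ measure one, and give $\SL_2(F_v)$ the Gelfand--Leray measure $dg$ of the equation $\det g=1$. Then $\vol(H)\leq1/n$. Let
\[
\mu_{t,v}=\delta(\tr g-t)\,dg
\]
be the Gelfand--Leray measure on the non-central elements of trace $t$, and put $\mu_t=\prod_{v\in S}\mu_{t,v}$.

Fix a finite place $v$. Write $\oo=\OO_v$, let $\varpi$ be a uniformizer, and let $q$ be the order of the residue field. The Ramanujan sums are
\[
r_0=1,\qquad r_j=q^j\mathbf 1_{\varpi^j\oo}-q^{j-1}\mathbf 1_{\varpi^{j-1}\oo}\quad(j\geq1).
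\]

\begin{lem}\label{local}
For $t\in\oo$, convolution with $f_{j,t}(g)=r_j(\tr g-t)$ on $L^2(G_v)$ has norm $O(q^{-j/2})$. If $t\neq\pm2$ and $d=v(t^2-4)$, its norm is also $O(q^{d-2j/3})$.
\end{lem}

\begin{proof}
The first bound is obtained as for distance sets over finite fields \cite{IR}. Choose a sign $s$ such that $a=2-st$ satisfies $v(a)\leq v(4)$. For $g,g'\in G_v$ we have
\[
\det(g-sg')-a=-s\bigl(\tr(g^{-1}g')-t\bigr).
\]
So the matrix $(f_{j,t}(g^{-1}g'))$, indexed by $\SL_2(\oo/\varpi^j)$, is a submatrix of the matrix $(r_j(\det(x-x')-a))$, indexed by $M_2(\oo/\varpi^j)$. The latter is diagonalized by additive characters. If $\psi$ is a primitive character of $\oo/\varpi^j$, its eigenvalues are
\[
q^{2j}\sum_{\alpha\in(\oo/\varpi^j)^\times}\psi(a\alpha+\alpha^{-1}\det w),\qquad w\in M_2(\oo/\varpi^j).
\]
Since $a$ divides $4$, these Kloosterman sums are $O(q^{j/2})$ by the Weil--Sali\'e bound, see \cite{BM}. Each point of $\SL_2(\oo/\varpi^j)$ has mass $q^{-3j}$, and the first bound follows.

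If $j\leq6d$, the second bound follows from the first. Let $j=1$ and $d=0$. The non-trivial irreducible characters of $\SL_2(\mathbb F_q)$ have degree at least $(q-1)/2$, and they are bounded by $2$ on the $q^2\pm q$ elements of trace $t$. This gives the bound $O(q^{-1})$.

Now let $j\geq2$ and $j>6d$. Put $m=\lfloor j/2\rfloor$ and $e=\lfloor d/2\rfloor$, so that $e+1\leq m$. Let $G(i)$ be the principal congruence subgroup of level $\varpi^i$ in $G_v$. Let $W=M_2(\oo)/\oo$, with the quadratic form $\disc=\tr^2-4\det$. The class function $f=f_{j,t}$ acts on an irreducible representation $\pi$ of $G_v/G(j)$ by the scalar $\lambda=(\dim\pi)^{-1}\int f\tr\pi$. The group $G(j-m)/G(j)\cong\mathfrak{sl}_2(\oo/\varpi^m)$ is abelian, with dual $W/\varpi^mW$. Its characters occurring in $\pi$ form one orbit and have equal multiplicities. Let $w$ be one of them. Since $\pi(g)$ permutes the eigenspaces,
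\begin{equation}\label{stab}
|\lambda|\leq\int_{\operatorname{Stab}(w)}|f(g)|\,dg.
\end{equation}

If $f(g)\neq0$, then $v(\disc g)=d$, so the image of $g$ in $W$ is not divisible by $\varpi^{e+1}$. Hence on $gG(j-1-e)$ the trace is equidistributed modulo $\varpi^j$ over a coset of an ideal containing $\varpi^{j-1}$. Thus $f$ has mean zero on every coset of $G(j-1-e)$. If $\lambda\neq0$, it follows that $\pi$ is non-trivial on $G(j-1-e)$. This means that $w=\varpi^{e'}w_0$ with $e'\leq e$ and $w_0$ primitive in $W$.

An element $g$ of $\operatorname{Stab}(w)$ fixes $w_0$ modulo $\varpi^{m-e}$ and scalars. Taking traces shows that it commutes with a lift of $w_0$ modulo $\varpi^{m'}$, where $m'=\max(0,m-e-v(2))$. This lift is not scalar modulo $\varpi$, so the image of $g$ lies in the lattice $W'=\oo w_0+\varpi^{m'}W$, of volume $q^{-2m'}$.

Up to a bounded factor, $\mu_{t',v}$ is the Gelfand--Leray measure on $\{\disc=t'^2-4\}\subset W\otimes F_v$. The density of the push-forward of Haar measure on $W'$ under $\disc$ is invariant under multiplication by squares of units. It is therefore $O(q^d\vol(W'))$ at points of valuation $d$. Integrating over $t'$ and using $\int|r_j|\leq2$, we get $|\lambda|\ll q^{2d-2m}$ from \eqref{stab}. Our assumptions imply $2m\geq d+2j/3$, which completes the proof.
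\end{proof}

\begin{prop}\label{density}
For every $t\in\OO$ one has $\mu_t(H)\lee n^{-1/3}$. For $1\leq Z\leq P^C$,
\[
\sum_{|t|\leq Z}\mu_t(H)\lee n^{-1/3}+Z^2n^{-1}+Z^{6/5}n^{-2/5}.
\]
\end{prop}

\begin{proof}
For an ideal $\qq=\prod_{v\in S}\mathfrak p_v^{j_v}$ of norm $Q$, put $I_\qq(t)=\int_H\prod_vf_{j_v,t}$. The partial sums of the $r_j$ form an approximate identity, so Fatou's lemma gives $\mu_t(H)\leq\sum_\qq|I_\qq(t)|$. For any function $f$ one has $\langle f*\mathbf 1_H,\mathbf 1_H\rangle=\vol(H)\int_Hf$, because $H$ is a group. The trivial estimate and Lemma \ref{local} therefore give
\begin{equation}\label{Iq}
|I_\qq(t)|\lee\min\bigl(Q/n,\ Q^{-1/2},\ Q^{-2/3}\Nm\mathfrak d(t)\bigr),
\end{equation}
where $\mathfrak d(t)$ is the $S$-part of $t^2-4$, and the third bound is omitted for $t=\pm2$. By the second bound, the ideals with $Q>n^4Z^8$ contribute $\lee n^{-1}Z^{-2}$ for each $t$. The number of the remaining ideals is $\lee1$. Since $\min(Q/n,Q^{-1/2})\leq n^{-1/3}$, the first assertion follows on taking $Z=1$.

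If the $S$-parts of $t-2$ and $t+2$ are prescribed, with product $\mathfrak d$, there are $O(1+Z^2/\Nm\mathfrak d)$ possibilities for $t$ with $|t|\leq Z$. So there are $\lee1$ values of $t$ with $t=\pm2$ or $\Nm\mathfrak d(t)>Z^2$, and for these we use the first assertion. For the others, $\sum_t\Nm\mathfrak d(t)\lee Z^2$. Moreover, expanding the Ramanujan sums and counting elements of residue classes gives $\sum_{|t|\leq Z}|\prod_vf_{j_v,t}(g)|\lee Q+Z^2$ for every $g$. The sum of $|I_\qq(t)|$ over the remaining $t$ is thus
\[
\lee\min\bigl((Q+Z^2)/n,\ Z^2Q^{-2/3}\bigr)\leq Z^2n^{-1}+Z^{6/5}n^{-2/5}.\qedhere
\]
\end{proof}

\begin{lem}\label{cusps}
One has $\kappa\lee hn^{2/3}$ and $\sum_j\area(T_j)\lee n^{2/3}D^{1/2}$.
\end{lem}

\begin{proof}
Fix a frame $g$ belonging to $\cc_i$, and put $\mathfrak b=\cc_i^{-2}$. For $\lambda\in\mathfrak b$ put $\mathfrak m=\lambda\mathfrak b^{-1}$, and let $\fix(\lambda)$ be the number of fixed points of $gu(\lambda)g^{-1}$ on $\Gamma\backslash\Gamma_D$. If $\lambda\neq0$ and $\mathcal K$ is the $G_S$-conjugacy class of this element, then $\fix(\lambda)=n\mu_2(\mathcal K\cap H)/\mu_2(\mathcal K)$.

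At $v\in S$, the class is that of some $u(\lambda')$ with $v(\lambda')=v(\mathfrak m)$. It contains the elements of trace $2$ with first row $(1-\lambda'xx',\lambda'x^2)$, where $x\in\OO_v^\times$ and $x'\in\OO_v$. In terms of the first row $(\alpha,\beta)$ we have $\mu_{2,v}=d\alpha\,d\beta/|\beta|_v$, so the class has measure $\gg|\lambda'|_v$. Since $\fix(\lambda)$ depends only on $\lambda$ modulo $N\mathfrak b$, Proposition \ref{density} gives
\[
\fix(\lambda)\lee n^{2/3}\Nm(\mathfrak m+N\OO).
\]
Every cusp of $\Gamma$ above $g\infty$ comes from an orbit of $\mathfrak b$ on $\Gamma\backslash\Gamma_D$, and its lattice $\Lambda$ is the stabilizer. The number of orbits is the mean of $\fix$ over $\mathfrak b/N\mathfrak b$, which is $\lee n^{2/3}$. This proves the first bound.

The orbit has $[\mathfrak b:\Lambda]$ elements, all fixed by a shortest vector $\lambda$ of $\Lambda$. The corresponding torus has area $\asymp[\mathfrak b:\Lambda]\sqrt D/\Nm\mathfrak m$. Hence
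\[
\sum_j\area(T_j)\ll\sqrt D\sum_{i=1}^h\ \sum_{\substack{0\neq\lambda\in\cc_i^{-2}\\ \Nm\mathfrak m\leq P^C}}\frac{\fix(\lambda)}{\Nm\mathfrak m}.
\]
By genus theory, each ideal $\mathfrak m$ arises from $\lee1$ pairs $(i,\lambda)$. The sum of $\Nm(\mathfrak m+N\OO)/\Nm\mathfrak m$ over the ideals of norm at most $P^C$ is $\lee1$. This proves the second bound.
\end{proof}

\begin{prop}\label{PropE}
If $e^R$ is polynomially bounded, then
\[
\EE\ll e^{-bR}\vol(X)+\sum_j\area(T_j)+\kappa\log N+n^{1+\eps}D^{1/2+\eps}\sum_t\frac{\mu_t(H)}{(1+|t|)^{2b}},
\]
where $t\neq\pm2$ runs over the traces of elements of $\Gamma$ with $|t|\leq2e^{R/2}$. If $\Gamma$ is torsion-free, the term $\kappa\log N$ can be omitted.
\end{prop}

\begin{proof}
We split the sum in \eqref{defE} according to the type of $\gamma$. The parabolic elements fixing $\xi$ are translations by elements $\lambda$ of $\frac12\Lambda_\xi$, and $e^{-d(x,\gamma x)}\leq y_\xi^2/|\lambda|^2$. After unfolding, the $j$-th cusp contributes
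\[
\ll\area(T_j)\sum_{\lambda\neq0}|\lambda|^{-2-2b}\int_0^{y_0}y^{2b-1}dy\ll\area(T_j).
\]

If $t^2-4$ is a non-zero square in $F$, the eigenvalues of $\gamma$ are units of $\OO$. Then $D\in\{3,4\}$, and $\gamma$ is a rotation about a geodesic joining two cusps. There are $O(\kappa)$ such classes in $\GG$. The primitive eigenvectors $v,v'\in\OO^2$ have $|\det(v,v')|\asymp1$. Let $r$ be the distance to the axis and $s$ a suitable coordinate along it. Then $\|v\|^2\asymp e^{-s}\cosh r$ and $\|v'\|^2\asymp e^s\cosh r$, so $|s|\leq r+\log N+O(1)$ on $\XT$ by \eqref{height}. Each class therefore contributes $\ll\int_0^\infty(r+\log N)e^{-2br}dr\ll\log N$.

Now fix $t$ such that $t^2-4$ is not a square. It contributes only if $|t|\leq2e^{R/2}$. Let $\chi$ be the quadratic character of $F(\sqrt{t^2-4})/F$. Let $\Phi$ be the product of $\Phi_\infty(g)=e^{-(1+b)d(o,go)}$, where $o=(0,1)$, with the characteristic function of $H\times\prod_{v\notin S}G_v$. By strong approximation, the contribution of $t$ is at most
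\[
\vol(X)\int_{\SL_2(F)\backslash\SL_2(\mathbb A_F)}\ \sum_{\gamma\in\SL_2(F),\ \tr\gamma=t}\Phi(g^{-1}\gamma g)\,dg,
\]
where $dg$ is the Tamagawa measure, of total mass one. We unfold as in Siegel's mass formula \cite{We}. The centralizers are norm one tori, of Tamagawa number $2$ \cite{On}. By the Hasse norm theorem, distinct rational classes lie in distinct adelic classes. So the integral is
\[
\ll D^{-1}L(1,\chi)\,\mu_{t,\infty}(\Phi_\infty)\,\mu_t(H)\prod_{v\in S}L_v(1,\chi)^{-1}\prod_{v\notin S}\frac{\mu_{t,v}(G_v)}{L_v(1,\chi)}.
\]
For $v\nmid2(t^2-4)$ we have $\mu_{t,v}(G_v)=1+\chi(v)/q_v$, and the corresponding factor is at most $1$. The other local factors are $O(1)$ by Lemma \ref{local}, and $L(1,\chi)\lee1$.

In suitable coordinates, $\mu_{t,\infty}$ is the measure $d^2x_1d^2x_2/|x_3|^2$ on the complex quadric $x_1^2+x_2^2+x_3^2=t^2-4$. Treating separately the regions where each $|x_i|$ is largest, we find that the set $\{\|g\|\leq r\}$ has measure $O(r^2)$. It is empty unless $r\gg1+|t|$. Since $\Phi_\infty(g)\asymp\|g\|^{-2-2b}$, we get $\mu_{t,\infty}(\Phi_\infty)\ll(1+|t|)^{-2b}$. The proposition follows from $\vol(X)\asymp nD^{3/2}$.
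\end{proof}

\section{Integrality of Eisenstein classes}\label{seceis}

It remains to bound $\Reg_1$ from above. For integers $a\geq0$, $c\geq1$ and for $x\in F$, the Eisenstein--Kronecker number is defined by analytic continuation as
\[
K_{a,c}(x)=\sum_{0\neq\alpha\in x+\OO}\bar\alpha^a\alpha^{-c}|\alpha|^{-2s}\Big|_{s=0}.
\]
Put $A=\sqrt D/2\pi$. Choose $\Omega\in\C^\times$ such that the invariants of the lattice $\Omega\OO$ satisfy $g_2^3-27g_3^2=1$, and let $j_D=1728g_2^3$ be its $j$-invariant. The next lemma is a quantitative form of Damerell's theorem.

\begin{lem}\label{EK}
There is a positive integer $C$ with the following property. If $a+c\leq k+l+2$ and $x\in m^{-1}\OO$, then $(CmD)^CA^{-a}\Omega^{-a-c}K_{a,c}(x)$ is an algebraic integer. Its image under any $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ has absolute value at most $(mD\max(1,|\sigma j_D|))^{O(1)}$.
\end{lem}

\begin{proof}
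By homogeneity we may work with the lattice $\Omega\OO$ and drop the power of $\Omega$. In this proof $A$, $K_{a,c}$ and the Weierstrass functions refer to that lattice, and $x$ is an $m$-torsion point. Put $s_2=K_{0,2}(0)$ and $\theta(z)=e^{-s_2z^2/2}\sigma_W(z)$, where $\sigma_W$ is the Weierstrass sigma function. Take $x=0$ if $x$ is a lattice point. Bannai and Kobayashi \cite[Introduction, Theorem 1]{BK} prove that
\[
e^{-w\bar x/A}\frac{\theta(x+z+w)}{\theta(x+z)\theta(w)}=\frac{\delta_{x,0}}z+\frac1w+\sum_{a\geq0,\,c\geq1}(-1)^{a+c-1}\frac{K_{a,c}(x)}{a!\,A^a}z^{c-1}w^a.
\]
Since $(\log\theta)''=-\wp-s_2$, the number $A^{-a}K_{a,c}(x)$ is a universal polynomial with rational coefficients in $g_2$, $g_3$, $s_2$ and, if $x\neq0$, in $\wp(x)$, $\wp'(x)$ and
\[
s_1(x)=\theta'(x)/\theta(x)-\bar x/A.
\]
It suffices to prove the two assertions for these six numbers.

For $g_2$ and $g_3$ they follow from $(12g_2)^3=j_D$, $(216g_3)^2=j_D-1728$ and the integrality of $j_D$. The division polynomials show that $m^2\wp(x)$ is integral up to a bounded power of $6$. On every elliptic curve over $\C$, the non-zero $m$-torsion points satisfy
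\[
|\wp(x)|\ll m^2\max(|g_2|^{1/2},|g_3|^{1/3}).
\]
Indeed, for $\Z+\Z\vartheta$ with $\vartheta$ in the fundamental domain, the maximum is $\gg1$ and $|\wp(x)|\ll m^2$. Applying this to the conjugate curves settles $\wp(x)$, and the Weierstrass equation settles $\wp'(x)$.

The function $s_1$ is odd and periodic. The Frobenius--Stickelberger identity reads
\[
\bigl(s_1(x)+s_1(x')-s_1(x+x')\bigr)^2=\wp(x)+\wp(x')+\wp(x+x').
\]
If $x$ has exact order $m'$, the sum of the expressions in parentheses over $x'=x,2x,\dots,(m'-2)x$ is $m's_1(x)$. This settles $s_1(x)$. Finally, $K_{0,2}(x)=\wp(x)+s_2$ for $x\neq0$. Summing $K_{0,2}$ over the kernel of multiplication by $\sqrt{-D}$ gives $-Ds_2$. So $-2Ds_2$ is a sum of $D-1$ values of $\wp$ at $D$-torsion points, which settles $s_2$.
\end{proof}

For $0\neq v=(\alpha,\beta)\in\C^2$, let $v^\perp:\HH\to\C^2$ be the vector which is orthogonal to $v$ for \eqref{norm} and satisfies $\det(v,v^\perp)=1$. Define a $V$-valued $1$-form by
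\[
\omega_v=\det(dv^\perp,v^\perp)\,(v^\perp)^k\,(\bar\alpha\bar e_1+\bar\beta\bar e_2)^l.
\]
Then $\omega_{e_1}=\omega^+$, $g_*\omega_v=\omega_{gv}$ and $\omega_{\lambda v}=\lambda^{-k-2}\bar\lambda^l\omega_v$. In particular $\omega_v$ is closed. Explicitly,
\[
v^\perp=\|v\|^{-2}\,u(z)\bigl(-y\bar\beta,\ y^{-1}(\bar\alpha-\bar z\bar\beta)\bigr).
\]
So at each point of $\HH$ we have $\omega_v=\Pi(\bar\alpha,\bar\beta)\|v\|^{-2k-4}$, where $\Pi$ is a homogeneous polynomial of degree $k+l+2$.

Let $\mathcal S$ be the group of functions $\phi:F^2\to\Z$ which are supported on a lattice and periodic under a lattice. It is generated by the characteristic functions of the sets $m(x+\OO^2)$, with $m\geq1$ an integer and $x\in F^2$. For $\phi\in\mathcal S$ and large $\Real s$ put
\[
E_\phi(s)=\sum_{v\neq0}\phi(v)\|v\|^{-2s}\omega_v.
\]

\begin{lem}\label{Eis}
The series $E_\phi(s)$ extends to an entire function. The form $E_\phi=E_\phi(0)$ is closed, and $g_*E_\phi=E_{g\phi}$ for $g\in\SL_2(F)$. Let $\phi$ be the characteristic function of $(x_1,x_2)+\OO^2$. As $y\to\infty$, the form $E_\phi$ differs by an exponentially small term from
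\begin{equation}\label{const}
\mathbf 1_\OO(x_2)K_{l,k+2}(x_1)\,\omega^++\frac{(-1)^{k+1}}{(k+1)A}K_{l+1,k+1}(x_2)\,\omega^-.
\end{equation}
The coefficients of the integral of $E_\phi$ over the geodesic $z=0$ are integer multiples of the numbers
\[
\frac1{k+1}K_{a,i+1}(x_1)K_{l-a,k-i+1}(x_2),\qquad0\leq a\leq l,\quad0\leq i\leq k.
\]
\end{lem}

\begin{proof}
The coefficients of $E_\phi(s)$ and of $s^{-1}dE_\phi(s)$ are Epstein zeta functions with homogeneous polynomial numerators. Under $v\mapsto e^{i\varphi}v$ these numerators are multiplied by $e^{-i(k+l+2)\varphi}$, so they have mean zero on spheres. Poisson summation for the associated theta series shows that both functions are entire, and smooth on $\HH$. Hence $dE_\phi=0$. Equivariance follows by continuation.

The terms with $\beta=0$ give a multiple of $y^s\omega^+$, whose value at $s=0$ is the first term of \eqref{const}. For $\beta\neq0$ apply Poisson summation in $\alpha$. The non-zero frequencies give $K$-Bessel functions, whose sum decays exponentially, locally uniformly for $\Real s>-1$. The zero frequency is $(\pi A)^{-1}$ times
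\begin{equation}\label{zero}
\int_\C\|v\|^{-2s}\omega_{(\alpha,\beta)}\,d^2\alpha=\frac{(-1)^{k+1}\pi}{k+1+s}\,y^{-s}|\beta|^{-2s}\,\frac{\bar\beta^{l+1}}{\beta^{k+1}}\,\omega^-.
\end{equation}
Both sides of \eqref{zero} are invariant under all $u(\lambda)$, so it suffices to check it at $z=0$. There only the term $\Pi(0,\bar\beta)$ survives the integration, and $\omega_{e_2}=(-1)^{k+1}y^{-2}\omega^-$. Summing over $\beta$ gives \eqref{const}.

The forms $\omega^\pm$ have no $dy$-component. Applying the above at both cusps $\infty$ and $0$, we see that the integral of $E_\phi(s)$ over $z=0$ is holomorphic for $\Real s>-1$. For large $\Real s$ we integrate term by term. If $\alpha\beta=0$, then $v^\perp$ is constant on the geodesic and the term vanishes. Otherwise, use the parameter $r=y|\beta|^2/\|v\|^2\in(0,1)$. Then
\[
v^\perp=\Bigl(-\frac r\beta,\frac{1-r}\alpha\Bigr),\qquad\det(dv^\perp,v^\perp)=-\frac{dr}{\alpha\beta},\qquad\|v\|^2=\frac{|\alpha\beta|}{\sqrt{r(1-r)}}.
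\]
After expanding the powers, the sums over $\alpha$ and $\beta$ separate. At $s=0$ the remaining integrals are $\binom ki\int_0^1r^{k-i}(1-r)^idr=1/(k+1)$.
\end{proof}

The constant terms and the periods have the same transcendental factor, so we put $\widetilde E_\phi=A^{-l}\Omega^{-k-l-2}E_\phi$.

\begin{lem}\label{integral}
Let $\phi\in\mathcal S$ be $\Gamma$-invariant, $\OO^2$-periodic and supported in $m^{-1}\OO^2$. For a positive integer $C$, the class of $(CmD)^C\widetilde E_\phi$ in $H^1(\GG;V)$ is represented by a cocycle whose values have algebraic integers as coefficients.
\end{lem}

\begin{proof}
For $\psi\in\mathcal S$ let $\Phi_\psi$ be the primitive of $\widetilde E_\psi$ with $\lim_{y\to\infty}\Phi_\psi(0,y)=0$. For $g\in\SL_2(F)$, the difference $\mathsf c(g,\psi)=g_*\Phi_\psi-\Phi_{g\psi}$ is a constant in $V$, and
\begin{equation}\label{cocycle}
\mathsf c(gg',\psi)=g\,\mathsf c(g',\psi)+\mathsf c(g,g'\psi).
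\end{equation}
Up to sign, $\mathsf c(\cdot,\phi)$ represents the class of $\widetilde E_\phi$.

Fix a prime $p$. Let $\mathcal S_p$ consist of those $\psi\in\mathcal S$ which are $e\OO^2$-periodic and supported in $(em)^{-1}\OO^2$ for some integer $e$ prime to $p$. This set contains $\phi$ and is stable under $\SL_2(\OO\otimes\Z_{(p)})$. The ring $\OO\otimes\Z_{(p)}$ is semi-local, so this group is generated by its elements $u(\lambda)$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

Let $\psi\in\mathcal S_p$. Letting $y\to\infty$, we see that $u(-\lambda)\mathsf c(u(\lambda),\psi)$ is the integral of the constant term of $\widetilde E_\psi$ from $0$ to $-\lambda$. Likewise, $-w^{-1}\mathsf c(w,\psi)$ is the integral of $\widetilde E_\psi$ over $z=0$. Now $\psi$ is an integral combination of characteristic functions of sets $e(x+\OO^2)$ with $x\in(e^2m)^{-1}\OO^2$. By Lemmas \ref{EK} and \ref{Eis}, both integrals are algebraic and become integral above $p$ after multiplication by $(CmD)^C$, with $C$ independent of $p$. By \eqref{cocycle} the same holds for $\mathsf c(\gamma,\phi)$ for all $\gamma\in\Gamma$. As $p$ was arbitrary, the lemma follows.
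\end{proof}

\begin{prop}\label{PropReg}
One has $\log\Reg_1\leq C\kappa\bigl(\log P+h^{-1}\sqrt D\log^2D\bigr)$.
\end{prop}

\begin{proof}
We first show that $H^1(\Gamma(N);V)$ is spanned by the classes $E_\phi$, where $\phi$ is the characteristic function of a set
\begin{equation}\label{sets}
v+N\cc\OO^2,\qquad\cc\text{ a fractional ideal},\quad v\in\cc\OO^2.
\end{equation}
By Lemma \ref{cusp} and Poincar\'e duality, the complex dimension of $H^1(\Gamma(N);V)$ is half that of the first cohomology of the boundary. So it equals the number of cusps of $\Gamma(N)$. Choose frames $g_j$ at these cusps and put $v_j=g_je_1$. The $\omega^+$-coordinate of $E_\phi$ in the frame $g_j$ is
\[
a_j(\phi)=\sum_{\lambda\in F^\times}\phi(\lambda v_j)\lambda^{-k-2}\bar\lambda^l.
\]
This converges absolutely, because $k>l$. It suffices to show that the functionals $a_j$ are linearly independent on the sets \eqref{sets}.

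Let $\cc$ be the ideal generated by the entries of $v_i$. By strong approximation, $\Gamma(N)v_i$ consists of the vectors in $v_i+N\cc\OO^2$ whose entries generate $\cc$. Its characteristic function $\psi_i$ satisfies $a_j(\psi_i)=\delta_{ij}$. On the other hand, M\"obius inversion over the ideals $\mathfrak b$ prime to $N$ expresses $\psi_i$ through the sets $(v_i+N\cc\OO^2)\cap\mathfrak b\cc\OO^2$, which are of the form \eqref{sets}. The resulting series for $a_j(\psi_i)$ converges absolutely. So a linear relation between the $a_j$ on the sets \eqref{sets} also holds for all $\psi_i$, and is trivial.

Scaling a set by $F^\times$ multiplies $E_\phi$ by a constant. We may thus restrict to the sets $x+\cc_i\OO^2$ with $x\in N^{-1}\cc_i\OO^2$. Summing over $\Gamma/\Gamma(N)$ gives classes which span $H^1(\Gamma;V)$. They satisfy the hypotheses of Lemma \ref{integral} with $m=Nm_i$.

Let $\mathcal L=H^1(\GG;L_0)_{free}$. This is a projective $\OO$-module of rank $r\leq2\kappa$, and $\mathcal L\otimes_\OO\C=H^1(\Gamma;V)$. We may assume that $r\geq1$. We have obtained a finite extension $F'/F$ and a complex basis $E_1,\dots,E_r$ of $H^1(\Gamma;V)$ contained in $\mathcal L\otimes_\OO\OO_{F'}$. The coordinates are $F$-rational linear forms by \eqref{int1}, so they commute with the embeddings $\sigma:F'\to\C$ over $F$. By Lemma \ref{Eis}, each coordinate of $E_i$ is a combination of polynomially many of the numbers in Lemma \ref{EK}, with polynomially bounded $m$ and polynomially bounded rational coefficients. Hence \eqref{coord} gives
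\[
\log\|\sigma E_i\|\leq C\bigl(\log P+\log\max(1,|\sigma j_D|)\bigr).
\]
As $\sigma$ varies, $\sigma j_D$ runs equally often through the values $j(\vartheta_i)$. The ideals $\cc_i^{-1}$ are distinct, so
\[
\sum_{i=1}^h\log\max(1,|j(\vartheta_i)|)\ll\sum_{i=1}^h\frac{\sqrt D}{m_i}\ll\sqrt D\log^2D.
\]

By Steinitz's theorem, $\mathcal L=\OO\eta_1\oplus\dots\oplus\OO\eta_{r-1}\oplus\cc_i^{-1}\eta_r$ for some $i$. Put $\eta=\eta_1\wedge\dots\wedge\eta_r$. Then $\covol\mathcal L\leq D^r\|\eta\|^2$, and $E_1\wedge\dots\wedge E_r=\lambda\eta$ with $0\neq\lambda\in\OO_{F'}$. For every $\sigma$, Hadamard's inequality gives $|\sigma\lambda|\,\|\eta\|\leq\prod_i\|\sigma E_i\|$. Since $\prod_\sigma|\sigma\lambda|\geq1$, averaging the logarithms over $\sigma$ gives the asserted bound for $\log\covol\mathcal L$. By Lemma \ref{lattice}, passing from $L_0$ to $L$ costs $O(\kappa\log P)$.
\end{proof}

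\section{Proof of the main results}\label{secproof}

The map $H_1(\Gamma;L)\to H_1(\GG;L)$ is onto, and its kernel is a quotient of $L/2L$. By the universal coefficient theorem,
\[
\log|H_1(\Gamma;L)_{tors}|=\log|H^2(\GG;L^*)_{tors}|+O(1).
\]
Since $L^*$ is again an invariant lattice in $V$, it suffices to prove both theorems with $H^2(\GG;L)$ in place of $H_1(\Gamma;L)$.

\begin{proof}[Proof of Theorem \ref{Main}]
We have $\kappa\ll\sum_j\area(T_j)$. So Lemma \ref{easyreg}, Proposition \ref{PropReg} and Lemma \ref{cusps} give $|\log\Reg_q|\lee n^{2/3}D^{1/2}$ for $q=1,2$. By Propositions \ref{PropRT} and \ref{PropHom},
\[
\bigl|\log|H^2(\GG;L)_{tors}|-c_{k,l}\vol(X)\bigr|\lee\EE+n^{2/3}D^{1/2}.
\]
We bound $\EE$ by Proposition \ref{PropE}. Its second and third terms are $\lee n^{2/3}D^{1/2}$. We may assume that $\eps<1/2$.

If $k-l\geq2$, take $b=1-\eps$ and $R=10+\log(nD^{3/2})$. Then $e^{-bR}\vol(X)$ and $\sum_t(1+|t|)^{-2b}$ are both $O(e^{\eps R})$. The first part of Proposition \ref{density} gives $\EE\ll(nD)^{4\eps}n^{2/3}D^{1/2}$.

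If $k-l=1$, take $b=\frac12-\eps$ and $R=10+\frac23\log(nD^{3/2})$. Then $e^{-bR}\vol(X)\ll\vol(X)^{2/3+\eps}$. Split the traces into dyadic ranges $1+|t|\asymp Z$, with $Z\ll n^{1/3}D^{1/2}$. By the second part of Proposition \ref{density}, each range contributes
\begin{align*}
&\lee nD^{1/2}Z^{2\eps-1}\bigl(n^{-1/3}+Z^2n^{-1}+Z^{6/5}n^{-2/5}\bigr)\\
&\ll Z^{2\eps}\bigl(n^{2/3}D^{1/2}+n^{1/3}D+n^{2/3}D^{3/5}\bigr).
\end{align*}
Since $\vol(X)^{2/3}\asymp n^{2/3}D$ and $\eps$ is arbitrary, the theorem follows in both cases.
\end{proof}

Corollary \ref{Cor}(a) follows by applying the theorem to $L(m)$ and $L(m)^*$, since the stated limit is $2c_{2m,0}$. Part (b) is the case $n=1$.

\begin{proof}[Proof of Theorem \ref{Sharp}]
Constants may now depend on $D$ and $L$. Let $\Gamma=\Gamma(p)$ and $N=3p$. In a frame, the lattice of a cusp is $p\cc_i^{-2}$. Hence $n\asymp p^6$ and $\kappa\asymp p^4$, and the tori $T_j$ lie at height $\asymp p$ and have bounded diameter. Take $b=5/4<\nu$ and $R=10+\log n$. All traces are congruent to $2$ modulo $p^2$. So Propositions \ref{density} and \ref{PropE} give $\EE\ll\kappa$, and Propositions \ref{PropRT} and \ref{PropHom} give
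\begin{equation}\label{defect}
c_{k,0}\,v_p-\log|H^2(\Gamma;L)_{tors}|=\log\Reg_1-\log\Reg_2+O(\kappa\log\log p).
\end{equation}
We have $\kappa\log p\asymp v_p^{2/3}\log v_p$. The upper bound thus follows from Lemma \ref{easyreg} and Proposition \ref{PropReg}.

For the lower bound choose a frame $g_j$ at each cusp. The periods of $\omega^\pm$ over $p\OO$ are divisible by $p$ up to bounded denominators, and $\varrho/p^2$ takes finitely many values. The proof of \eqref{int2} and \eqref{int1} therefore shows that the integral classes on $T_j$ are commensurable, with bounded indices, with the $\OO$-span of $\omega^\pm/p$ and $\omega^\circ/p^2$. Both $\omega^+/p$ and $\omega^\circ/p^2$ have norm $\asymp p^{k/2}$ on $T_j$. Lemma \ref{cusp} and the sequence \eqref{exact} for $\Gamma(p)$ give
\[
\log\Reg_2=k\kappa\log p+O(\kappa).
\]
Let $a^\pm:H^1(\Gamma;V)\to\C^\kappa$ record the coefficients of $\omega^\pm/p$, and let $\mathcal L=H^1(\Gamma;L)_{free}$. The map $a^+$ is an isomorphism, as in the proof of Proposition \ref{PropReg}. Orthogonal projection does not increase volumes, so
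\begin{equation}\label{ratio}
\log\Reg_1-\log\Reg_2\geq\log\covol a^+(\mathcal L)-O(\kappa).
\end{equation}

Let $B=a^-(a^+)^{-1}$, let $r$ be its rank, and let $\mathsf m$ be a non-zero $r\times r$ minor of $B$. Replace the $r$ components of $a^+$ indexed by the columns of this minor with the components of $a^-$ indexed by its rows. This gives an isomorphism onto $\C^\kappa$ whose determinant relative to $a^+$ is $\pm\mathsf m$. It maps $\mathcal L$ into $C^{-1}\OO^\kappa$ for a fixed integer $C$. Hence
\begin{equation}\label{minor}
\log\covol a^+(\mathcal L)\geq-2\log|\mathsf m|-O(\kappa).
\end{equation}

We claim that each row of $B$ has Euclidean norm $O(1/p)$. As $k\geq3$, the series $\sum_{v\in\Gamma g_je_1}\omega_v$ converges absolutely. It is closed, and its $\omega^+$-coordinate in the frame $g_i$ is $\delta_{ij}$. So its $\omega^-$-coordinate in that frame is $B_{ij}$. Let $\Lambda$ be the lattice of the $i$-th cusp. By \eqref{zero},
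\[
B_{ij}=\frac{(-1)^{k+1}\pi}{(k+1)\area(\C/\Lambda)}\sum_{(\alpha,\beta)}\beta^{-k-2},
\]
where $(\alpha,\beta)$ runs over $g_i^{-1}\Gamma g_je_1$ with $\beta\neq0$ and with $\alpha$ taken modulo $\beta\Lambda$. For fixed $i$, the sets $g_i^{-1}\Gamma g_je_1$ are disjoint subsets of a fixed lattice $C^{-1}\OO^2$, and each lies in one coset of $pC^{-1}\OO^2$. A given $\beta$ therefore occurs $O(|\beta|^2)$ times for each $j$, and $O(p^2|\beta|^2)$ times in total. Since $\sum|\beta|^{-k}$ converges, we get $|B_{ij}|\ll p^{-2}$ and $\sum_j|B_{ij}|\ll1$. This proves the claim, and Hadamard's inequality gives
\begin{equation}\label{hadamard}
-\log|\mathsf m|\geq r\log p-O(\kappa).
\end{equation}

It remains to show that $r\gg\kappa$. Let $\mathbb F=\OO/p$, and for $a\in\mathbb F$ put
\[
K(a)=\sum_{0\neq\beta\equiv a\ (p)}\bar\beta\beta^{-k-1}.
\]
Let $\phi$ be the characteristic function of $x+p\OO^2$, with $x\in\OO^2$. By \eqref{const}, the $\omega^-$-coordinate of $E_\phi$ in a frame $\gamma\in\Gamma_D$ is $K(\det(\gamma e_1,x))$, up to a non-zero factor independent of $\gamma$ and $x$. So $r$ is at least the dimension of the span of the functions $x\mapsto K(\det(v,x))$ on $\mathbb F^2$, where $0\neq v\in\mathbb F^2$.

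For a character $\chi$ of $\mathbb F^\times$, extended by zero, put $\widehat K(\chi)=\sum_a\chi(a)K(a)$. If $\chi\neq1$ and $\widehat K(\chi)\neq0$, the span contains all the functions $\bar\chi(\det(v,x))$. These are pairwise orthogonal as $\chi\neq1$ and the line $\mathbb Fv$ vary. We have $\widehat K(\chi)\ll1$ and $K(1)=1+O(p^{-k})$. By Parseval's identity, $\widehat K(\chi)\neq0$ for $\gg p^2$ characters. As there are $p^2+1$ lines, $r\gg p^4\asymp\kappa$.

Combining \eqref{defect}, \eqref{ratio}, \eqref{minor} and \eqref{hadamard} proves the lower bound.
\end{proof}

\begin{bmrk}
The conjecture of Bergeron and Venkatesh also concerns the case $k=l$, which includes trivial coefficients. We prove nothing in that case. The gap \eqref{gap} disappears, and cusp forms may contribute to the regulators. For $k\neq l$ we have shown that the exponent $2/3$ is optimal only when $l=0$ and $k\geq3$, and we have not determined how the constants depend on $k$ and $l$.
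\end{bmrk}

\begin{thebibliography}{BCG}

\bibitem[ABB]{ABB} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017).

\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem[BK]{BK} K. Bannai, S. Kobayashi, \emph{Algebraic theta functions and the $p$-adic interpolation of Eisenstein--Kronecker numbers}, Duke Math. J. \textbf{153} (2010); arXiv:math/0610163.

\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. E. Garcia, \emph{Eisenstein cohomology classes for $\mathrm{GL}_N$ over imaginary quadratic fields}, arXiv:2107.01992.

\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013).

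\bibitem[Be]{Be} T. Berland, \emph{Asymptotic behaviour of analytic torsion and cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.

\bibitem[Br]{Br} K. S. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem[BM]{BM} R. W. Bruggeman, R. J. Miatello, \emph{Estimates of Kloosterman sums for groups of real rank one}, Duke Math. J. \textbf{80} (1995).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[EGM]{EGM} J. Elstrodt, F. Grunewald, J. Mennicke, \emph{Groups acting on hyperbolic space}, Springer, 1998.

\bibitem[Fr]{Fr} M. Fr\k{a}czyk, \emph{Strong limit multiplicity for arithmetic hyperbolic surfaces and $3$-manifolds}, Invent. Math. \textbf{224} (2021).

\bibitem[GS]{GS} M. Gromov, M. A. Shubin, \emph{Von Neumann spectra near zero}, Geom. Funct. Anal. \textbf{1} (1991).

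\bibitem[IR]{IR} A. Iosevich, M. Rudnev, \emph{Erd\H{o}s distance problem in vector spaces over finite fields}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[It]{It} H. Ito, \emph{A function on the upper half space which is analogous to the imaginary part of $\log\eta(z)$}, J. Reine Angew. Math. \textbf{373} (1987).

\bibitem[IL]{IL} T. Iwaniec, A. Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993).

\bibitem[Mu]{Mu} W. M\"uller, \emph{Analytic torsion and $R$-torsion for unimodular representations}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem[MR]{MR} W. M\"uller, F. Rochon, \emph{Exponential growth of torsion in the cohomology of arithmetic hyperbolic manifolds}, Math. Z. \textbf{298} (2021); arXiv:1903.06207.

\bibitem[On]{On} T. Ono, \emph{On the Tamagawa number of algebraic tori}, Ann. of Math. \textbf{78} (1963).

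\bibitem[Pf]{Pf} J. Pfaff, \emph{Exponential growth of homological torsion for towers of congruence subgroups of Bianchi groups}, Ann. Global Anal. Geom. \textbf{45} (2014); arXiv:1302.3079.

\bibitem[PR]{PR} J. Pfaff, J. Raimbault, \emph{On the torsion in symmetric powers on congruence subgroups of Bianchi groups}, arXiv:1503.04785.

\bibitem[Ra1]{Ra1} J. Raimbault, \emph{Analytic, Reidemeister and homological torsion for congruence three-manifolds}, Ann. Fac. Sci. Toulouse Math. \textbf{28} (2019); arXiv:1307.2845.

\bibitem[Ra2]{Ra2} J. Raimbault, \emph{On the convergence of arithmetic orbifolds}, Ann. Inst. Fourier \textbf{67} (2017); arXiv:1311.5375.

\bibitem[Sc]{Sc} R. Sczech, \emph{Dedekindsummen mit elliptischen Funktionen}, Invent. Math. \textbf{76} (1984).

\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\end{thebibliography}
\end{document}
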